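# Maximum weight independent set in graphs excluding a planar odd minor

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every planar graph $H$, we give a polynomial-time algorithm for the maximum weight independent set problem on graphs with no $H$ odd minor. Hence, unless P = NP, the problem is polynomial on an odd-minor-closed class if and only if the class excludes a planar graph. This proves a conjecture of Fiorini, Kober and McFarland and answers the main question of Choi, Gorsky, Kim, McFarland and Wiederrecht. The theorem extends to quadratic binary optimization on signed graphs.

## 1. Introduction

A graph $H$ is an *odd minor* of $G$ if it can be obtained from $G$ by deleting vertices, deleting edges and contracting edge cuts. The maximum weight independent set problem (MWIS) is NP-hard on planar graphs [11]. By the grid theorem, it is polynomial on every minor-closed class that excludes a planar graph. Odd-minor-closed classes are much richer: excluding a triangle already leaves all bipartite graphs.

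Choi, Gorsky, Kim, McFarland and Wiederrecht [3] asked for which planar graphs $H$ the problem is polynomial on $H$-odd-minor-free graphs. Fiorini, Kober and McFarland [10] conjectured that it is polynomial for all of them.

**Previous results.** Polynomial algorithms were known for:

- graphs with no $K_4$ odd minor (Gerards [13]);
- graphs with boundedly many disjoint odd cycles, which is the case where $H$ is a disjoint union of triangles (Fiorini, Joret, Weltge and Yuditsky [9], after [1, 4]);
- graphs of bounded OCP-treewidth, that is, graphs excluding two particular planar grids, a "parity handle" and a "parity vortex" ([3], extending [9, 14, 17]);
- graphs given with an embedding of bounded genus that has boundedly many disjoint odd faces [10].

For general $H$, Tazari [20] gave an approximation scheme.

**New results.** A *signed graph* has a sign $\sigma_e\in\{\pm1\}$ on each edge. The sign of a walk is the product of the signs of its edges. The graph is *balanced* if all its cycles are positive. *Switching* at a vertex negates its incident non-loop edges. A *signed minor* is obtained by deletions, switchings and contractions of positive edges. For graphs with all edges negative, this is the odd minor relation.

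Orient each edge $e=uv$ arbitrarily and write $\delta_e x=(x_u-\sigma_e x_v)/2$. Given rationals $h_v$ and $J_e\ge0$, the *ground state problem* is to minimize

$$\Phi(s)=\sum_v h_vs_v+\sum_e J_e|\delta_e s|\qquad\text{over } s\in\{\pm1\}^V .$$

We call the variables $s_v$ *spins*. Up to a constant, every quadratic function of binary variables has this form.

**Theorem 1.** For every planar signed graph $H$, the ground state problem can be solved in polynomial time on signed graphs with no $H$ signed minor.

The algorithm is deterministic and needs no embedding or decomposition as input. Its exponent depends on $H$.

**Corollary 2.** Let $\mathcal C$ be an odd-minor-closed class of graphs. If $\mathcal C$ excludes a planar graph, then MWIS is polynomial on $\mathcal C$. Otherwise it is NP-hard on $\mathcal C$.

*Proof.* Make all edges negative and put $x=(1+s)/2$. Then $|\delta_{uv}s|=1-x_u-x_v+2x_ux_v$. So $-\sum_v w_vx_v+M\sum_{uv\in E}x_ux_v$ has the form $\Phi$, up to a constant. For large $M$, its minimizers are the maximum weight independent sets. The hardness is [11]. ∎

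A matrix $A$ with entries in $\{0,\pm1\}$ and two nonzeros per row defines a signed graph on its columns. Each row is an edge, which is negative when its two nonzeros are equal.

**Corollary 3.** Fix a planar signed graph $H$. If the signed graph of $A$ has no $H$ signed minor, then $\max\{w^{\mathsf T}x: Ax\le b,\ l\le x\le u,\ x\in\mathbb Z^n\}$ can be solved in polynomial time.

*Proof.* By [9, §3] (see also [3, Theorem 10.3]), the program reduces to MWIS on a subgraph of an all-negative, sign-preserving subdivision of the signed graph. Such graphs exclude a fixed planar signed minor by §2.1 below. ∎

**Method.** The key idea comes from [9], which builds on [4]. If binary variables are relaxed to integers, a solution becomes a flow in the dual of an embedded graph, subject to boundedly many homology constraints. The paths of this flow can be priced independently and assembled by dynamic programming.

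In [9] this requires odd cycles to be one-sided and vortices to be bipartite. For graphs without vortices, [10] removes the first requirement. Section 3 removes both, and allows arbitrary costs near boundedly many centres. Sections 4 and 5 allow arbitrary costs on any vertex set that roots no large grid minor. Sections 6 and 7 reduce Theorem 1 to that case.

## 2. Preliminaries

"Bounded" means bounded in terms of the fixed parameters. We write $N(X)$ for the set of neighbours of $X$ outside $X$, and $N[X]=X\cup N(X)$. Genus means Euler genus.

We forbid a value by giving it a sufficiently large cost. In particular, it suffices to compute optimal values. Every table entry passed up a recursion is an optimal value of part of the objective, so bit sizes stay polynomial.

### 2.1 Normalization

A signed graph $H$ is a signed minor of $G$ exactly when $G$ has a *model* of $H$. A model consists of disjoint trees, one per vertex of $H$, joined by internally disjoint paths, one per edge of $H$. After some switching, all tree edges must be positive and each path must have the sign of its edge.

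By subdividing and then triangulating $H$, we may assume that it is simple with minimum degree at least 3.

Loops of $G$ contribute constants to $\Phi$, so we delete them. Replace each positive edge $e$ by a path of two negative edges, and each negative edge $e$ by a path of three negative edges. Give the new edges coefficient $J_e$ and the new vertices $h=0$. Minimizing over the new spins recovers $\Phi$.

This creates no model of $H$. Indeed, every tree of a model contains an old vertex, by the degree condition, so pruning the trees gives a model in the old graph. Thus we may assume that **$G$ is simple and all its edges are negative.**

### 2.2 Cited results

We use the standard notions of an $h$-wall and of its rows, columns, bricks and subwalls, as in [9, §4.1].

**(F1)** [8] Connected graphs of bounded genus and bounded diameter have bounded treewidth.

**(F2)** [5] For fixed $\ell$, one can compute in polynomial time a rooted tree decomposition of adhesion at most $\ell$ with the following property. For every bag $\beta$ and every separation $(X,Y)$ of the graph of order at most $\ell$, we have $|X\cap\beta|\le\ell$ or $|Y\cap\beta|\le\ell$.

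**(F3)** [7, §4] Fix $g$ and $r$. Every sufficiently large wall embedded in a surface of genus at most $g$ has a *flat* $r$-subwall. This means that the perimeter of the subwall bounds a disc that is tiled by discs bounded by its bricks.

**(F4)** [21, Theorem 4.2] For every $h$ there are $\theta$ and a polynomial algorithm for the following task. The input is $G$ and $Z\subseteq V(G)$ such that, whenever $|S|\le\theta$, some component of $G-S$ contains more than $2|Z|/3$ vertices of $Z$. The output is an $h$-wall $W$ such that $|Y\cap Z|>2|Z|/3$ for every separation $(X,Y)$ of order less than $h$ in which $Y\setminus X$ contains a row and a column of $W$.

**(F5)** [12] For every $p$ there is $t\ge8p+2$ with the following property. If $G$ has a $K_t$ minor and no $K_p$ odd minor, then there is a set $A$ with $|A|<8p$ such that the unique block of $G-A$ meeting all branch sets disjoint from $A$ is bipartite.

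**(F6)** ([18, Theorem 2.11], as formulated in [9, §4.3]) For every $t$ there is $\alpha$ such that, for every $r$, there are $h\ge r$ and a polynomial algorithm as follows. Given $G$ and an $h$-wall $W$, it finds either a $K_t$ minor each of whose branch sets meets $t$ rows of $W$, or a *near-embedding*. A near-embedding consists of a set $A$ with $|A|\le\alpha$ and a decomposition of $G-A$ into edge-disjoint graphs $G_0,G_1,\dots$ such that:

- $G_0$ is embedded in a surface of genus at most $\alpha$, and distinct graphs $G_i$ meet only in vertices of $G_0$.
- Each *vortex* $G_i$, $i\ge1$, is assigned a closed disc that meets $G_0$ exactly in $\Omega_i=V(G_i\cap G_0)$, on its boundary. These discs have disjoint interiors.
- At most $\alpha$ vortices are *large*. The others are *small* and have $|\Omega_i|\le3$.
- A large vortex with boundary vertices $w_1,\dots,w_m$, in order, has a path decomposition $(X_1,\dots,X_m)$ with $w_j\in X_j$ and $|X_j\cap X_{j+1}|\le\alpha$.
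- $G-A$ contains an $r$-subwall $W_0$ of $W$, each of whose rows contains a vertex of $G_0$.

## 3. Arbitrary costs near boundedly many centres

A *map* is a connected multigraph, cellularly embedded in a closed surface, whose facial walks have length at most 3. Contracting a non-loop edge, while keeping loops and parallel edges, gives a map in the same surface.

A *$(g,D)$-instance* consists of a signed map $T$ of genus at most $g$, a set of *red* vertices, and variables and costs satisfying these conditions:

- Every face without a red vertex is a positive triangle on three distinct vertices.
- Each red vertex has a variable with at most $D$ values, where $D\ge2$. Every other vertex has a spin.
- Each vertex has an arbitrary cost depending on its value.
- Each edge with a red end has an arbitrary cost depending on the values of its ends. Every other edge has cost $J_e|\delta_es|$ with $J_e\ge0$.

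The task is to minimize the total cost.

**Proposition 4.** Fix $g,D,b,\rho$. There is a polynomial algorithm for $(g,D)$-instances given with at most $b$ vertices, called *centres*, such that every red vertex is within distance $\rho$ of a centre.

*Proof.* We may assume there is at least one centre. Let $m=|E(T)|$, and let $S$ be the set of vertices within distance $\rho+1$ of a centre. Then $T[S]$ has at most $b$ components.

Call a vertex *free* if it is outside $S$. Call an edge or face *free* if it is incident with a free vertex. Free edges and faces have no red vertices. The letter $\xi$ will denote an assignment to $S$.

**Step 1: moving the free costs onto edges.** This step is roof duality [16]. Up to a constant, the free vertices and edges contribute

$$\Psi(s)=\sum_{e\text{ free}}J_e|\delta_es|+\sum_{v\text{ free}}h_vs_v .$$

Let $x^*$ minimize $\Psi$ over the box given by $x_v\in[-1,1]$ for free $v$ and $x_v=0$ on $S$. Linear programming duality gives numbers $t_e\in[-J_e,J_e]$ with $t_e\delta_ex^*=J_e|\delta_ex^*|$, such that $x^*$ also minimizes

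$$\sum_{e\text{ free}}t_e\delta_ex+\sum_{v\text{ free}}h_vx_v=:\sum_v r_vx_v$$

over the box. Put $\varphi_e(y)=J_e|y|-t_ey\ge0$. Then $\Psi(s)=\sum_e\varphi_e(\delta_es)+\sum_v r_vs_v$.

Let $U=\{v:x^*_v\ne0\}$, and set $s_v=\operatorname{sign}x^*_v$ on $U$. Whatever the other spins are, the following hold.

- For every free $v$, we have $r_vs_v=-|r_v|$. Indeed, $r_v\neq0$ forces $x^*_v=-\operatorname{sign}r_v$.
- For every edge $e$ meeting $U$, we have $\varphi_e(\delta_es)=0$. Indeed, if $\delta_es\ne0$, then $\delta_ex^*$ is nonzero and has the same sign.

So, without changing the optimum, we may replace these vertex terms by constants and these functions $\varphi_e$ by zero. The objective becomes

$$c(\xi)+\sum_{e\text{ free}}\varphi_e(\delta_es). \tag{1}$$

Here $c$ is a sum of costs on the vertices and edges of $T[S]$. Each $\varphi_e$ is nonnegative, subadditive and positively homogeneous.

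Now allow free vertices to take any odd integer value. This does not change the optimum of (1). To see this, take such an assignment $z$ and replace its free values by their signs, obtaining $s$. If $\delta_es\ne0$, then $\delta_ez$ is a positive integer multiple of $\delta_es$. Hence $\varphi_e(\delta_es)\le\varphi_e(\delta_ez)$ for every $e$.

**Step 2: characterizing the vectors $\delta z$.** Each free face $f$ is a positive triangle. So there are signs $\varepsilon_{f,e}$ with $\sum_{e\in f}\varepsilon_{f,e}\delta_ez=0$ for all $z$. For an integer vector $y$ on the free edges, put

$$(\partial y)_f=\sum_{e\in f\text{ free}}\varepsilon_{f,e}\,y_e .$$

A free face $f$ has at most one non-free edge $e$. Define its *demand* to be $d_f(\xi)=-\varepsilon_{f,e}\delta_e\xi$ if this edge exists, and $0$ otherwise. Every $z$ extending $\xi$ satisfies $\partial(\delta z)=d(\xi)$.

Choose a forest $F$ of free edges that joins every free vertex to exactly one vertex of $S$. Add a spanning forest of $T[S]$, and then at most $b-1$ further free edges, to obtain a spanning tree of $T$. The remaining edges contain a spanning tree of the dual. By Euler's formula, at most $g$ edges belong to neither tree. The *test edges* are the free edges among these, together with the at most $b-1$ further edges.

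Given $\xi$ and $y$, there is a unique extension $z$ of $\xi$ with $\delta_ez=y_e$ on $F$. Its free values are odd integers. Let $\kappa=y-\delta z$. For a test edge $e$, following $F$ from its two ends gives

$$\kappa_e=\lambda_e(y)-\mu_e(\xi).$$

Here $\lambda_e$ is linear with integer coefficients in $[-2,2]$, and $\mu_e$ depends on at most two spins of $S$. Call these spins *anchors*. There are at most $2(g+b)$ anchors.

Suppose that

$$\partial y=d(\xi)\qquad\text{and}\qquad\lambda(y)=\mu(\xi). \tag{2}$$

Then $\partial\kappa=0$, and $\kappa$ is supported on free edges of the dual tree. A nonempty support would have a leaf, which would be a free face with $\partial\kappa\ne0$. So $\kappa=0$, that is, $y=\delta z$. Conversely, if $z$ extends $\xi$, then $y=\delta z$ satisfies (2).

The optimum is therefore the minimum of $c(\xi)+\sum_e\varphi_e(y_e)$ subject to (2). We try all values of the anchors, so $\mu$ is now a fixed vector.

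**Step 3: strands.** A *strand* is a dual walk $f_0,e_1,f_1,\dots,e_j,f_j$ along at most $m$ free edges, together with signs $y_1,\dots,y_j$ satisfying

$$\varepsilon_{f_i,e_i}y_i+\varepsilon_{f_i,e_{i+1}}y_{i+1}=0\qquad(0<i<j).$$

Its *vector* is $y=\sum_i y_i\mathbf 1_{e_i}$, its *cost* is $\sum_i\varphi_{e_i}(y_i)$, and its *type* is $\lambda(y)$. The vector $\partial y$ is supported on $\{f_0,f_j\}$. The strand is *closed* if $\partial y=0$.

There are polynomially many types. A cheapest strand with prescribed $\partial y$ and type is found by a shortest path computation. Its states record the number of steps, the first and last signed edges, the current face and the type so far. A knapsack recursion then finds, for each total type, a cheapest family of at most $m$ closed strands.

A *plan* consists of:

- an assignment $\xi$;
- a perfect matching of the faces with nonzero demand;
- for each matched pair $f,f'$, a strand with $\partial y=d_f\mathbf 1_f+d_{f'}\mathbf 1_{f'}$;
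- at most $m$ closed strands, such that the types of all the strands sum to $\mu$.

Its cost is $c(\xi)$ plus the costs of its strands. The strands may overlap or cross. The sum of their vectors satisfies (2), so by subadditivity every plan costs at least the optimum.

Conversely, let $s$ be an optimal solution of (1) with all spins in $\{\pm1\}$. Every free face has zero or two edges with $\delta_es\ne0$. So the free edges with $\delta_es\neq0$ form vertex-disjoint paths and cycles in the dual. The paths end exactly at the faces with nonzero demand. For the right anchor values, this gives a plan $\Pi$ whose cost is the optimum.

It remains to find a plan that costs no more than $\Pi$.

**Step 4: decomposing $\Pi$.** Let $N$ be the following subgraph of the dual. Its vertices are the faces incident with $S$, and its edges are dual to the edges with an end in $S$. It has maximum degree at most 3. The faces around each $v\in S$ are connected in $N$ through the edges at $v$, so $N$ has at most $b$ components.

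Let $K$ be obtained from $N$ by identifying each pair matched in $\Pi$. We claim that $K$ has bounded treewidth.

Let $N'$ be the union of $N$ and the dual paths of $\Pi$. Its vertices outside $N$ have degree 2. Suppress them, and add each $v\in S$ as a vertex adjacent to its incident faces. The resulting graph is embedded in the surface, and every vertex is within distance $2\rho+3$ of a centre. Its components therefore have bounded diameter. By (F1), this graph has bounded treewidth, and hence so does $N'$.

Now replace each vertex of $N'$ by two adjacent twins, which keeps the treewidth bounded. Use the first copies for $N$ and the second copies for the paths. This shows that $K$ is a minor of the new graph, and proves the claim.

Take a rooted binary tree decomposition of $K$ with bags of size at most a constant $q$, in which each node is the highest node of at most one vertex. For a node $x$, consider the vertices whose highest node lies in the subtree at $x$. Every edge leaving this set ends in the bag of $x$. Since $K$ has maximum degree at most 6, there are at most $6q$ such edges.

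Call $X\subseteq V(N)$ *narrow* if at most $12q$ edges of $N$ leave it. We have shown:

> $(*)$ The set $V(N)$ can be built from the unmatched faces and matched pairs of $\Pi$ by repeatedly taking unions of two disjoint sets, using only narrow sets.

A narrow set is a union of components of $N$ minus at most $12q$ edges. So there are at most $(m+1)^{12q}2^{b+12q}$ narrow sets, and we can list them without knowing $\Pi$.

**Step 5: the dynamic program.** A *labelling* of a face assigns values to its vertices in $S$, respecting the anchors. Two labellings *agree across* an edge if they agree on its ends in $S$. Labellings of all faces of $N$ that agree across all edges of $N$ are the same as assignments $\xi$. Charge each term of $c$ to one incident face. The labelling of a face then determines its charge and its demand, where non-free faces have demand zero.

A *partial plan* on $X\subseteq V(N)$ consists of agreeing labellings of the faces in $X$, a perfect matching of those with nonzero demand, and a strand for each pair as above. Its cost is the sum of the charges and strand costs. Its *record* consists of $X$, the values on the ends in $S$ of the edges leaving $X$, and the total type. For narrow $X$ there are polynomially many records.

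Start with the cheapest partial plans on single faces and on matched pairs. Process the narrow sets by increasing size. For each one, try all unions of two stored partial plans on complementary subsets that agree across the edges between them. Keep the cheapest result for each record. Finally, complete each stored partial plan on $V(N)$ with a cheapest family of closed strands of the missing type.

Every result is a plan. By induction along $(*)$, some result costs no more than $\Pi$. ∎

## 4. Rooted grids

A $k\times k$ grid minor is *rooted* in a vertex set if every branch set meets that set. See [15] for the general theory. The next lemma is in the spirit of Robertson and Seymour's work on surfaces [19]. We give a direct proof.

**Lemma 5.** For all $g,k$ there is $a$ with the following property. Let $T$ be a map of genus at most $g$ with $a$ vertices, called *terminals*. Suppose any two terminals are at distance greater than $a$ and cannot be separated by deleting at most $a$ other vertices. Then $T$ has a $k\times k$ grid minor rooted in the terminals.

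*Proof.* Put

$$p=2k+1,\quad M=2p(pk^2+1),\quad n=(g+1)^2(2M+1)+g,\quad a=(g+1)2^n(2n+1).$$

Let $\Sigma$ be the surface, and let $d$ denote distance in $T$.

**Step 1: nested cuts.** Let $F_0$ consist of one terminal $t_0$. For $j=1,\dots,n$, let $P$ be a shortest path from $F_{j-1}$ to the set of unused terminals. Call its last vertex $t_j$, and let $F_j$ be the tree $F_{j-1}\cup P$.

If $t$ is still unused and $u\in P$, then $d(u,t)\ge d(u,t_j)$, and so $d(u,t)>a/2$. Thus all unused terminals are at distance greater than $a/2$ from $F_j$.

We also have

$$d_{F_j}(u,v)\le(2^j-1)\,d(u,v)\qquad(u,v\in F_j). \tag{3}$$

By induction, it suffices to check this for $u\in P$ and $v\in F_{j-1}$. Let $x$ be the first vertex of $P$. Then $d_P(u,x)\le d(u,v)$, so $d(x,v)\le2d(u,v)$. Applying the induction hypothesis to $x,v$ gives (3).

Let $W_j$ be the set of vertices within distance $j$ of $F_j$. It contains no unused terminal. Extend $F_j$ to a spanning tree of $T[W_j]$ by breadth-first search. By (3), every fundamental cycle has length at most $2^j(2j+1)$.

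We claim that all unused terminals lie in one component of $T-W_j$. Suppose $t$ and $t'$ do not, and fix faces $f$ and $f'$ incident with them. Work modulo 2. Let $C$ be the set of faces incident with the component of $t$. Faces have length at most 3, so no face meets two components. Hence $C$ contains $f$ but not $f'$, and its boundary lies in $T[W_j]$.

Choose at most $g$ fundamental cycles whose classes form a basis of the image of the cycle space of $T[W_j]$ in $H_1(\Sigma;\mathbb Z_2)$. Adding suitable basis cycles to any fundamental cycle makes it null-homologous. So the boundary of $C$ is a sum of boundaries of face sets $C_i$, where each boundary lies in $T[W_j]$ and has at most $(g+1)2^j(2j+1)\le a$ vertices.

The sum $C+\sum_iC_i$ has no boundary, so it contains all faces or none. Thus some $C_i$ contains exactly one of $f,f'$. The vertices on its boundary separate $t$ from $t'$, a contradiction. This proves the claim.

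Let $U_j$ be the component containing the unused terminals, and let $Y_j=V(T)\setminus U_j$. Both sets induce connected subgraphs. We have $U_{j+1}\subseteq U_j$. Also, a vertex of $U_j$ with a neighbour in $Y_j$ has a neighbour in $W_j$. Therefore

$$N[Y_j]\subseteq Y_{j+1},\qquad t_0\in Y_0,\qquad t_j\in Y_j\setminus Y_{j-1}.$$

**Step 2: a long annulus.** Mark the midpoint of every edge between $Y_j$ and $U_j$. Each face has zero or two marked sides. Joining the marks inside each face gives a system $\Gamma_j$ of disjoint simple closed curves.

Since $N[Y_j]\subseteq Y_{j+1}$, no face is crossed by two systems. Every piece of a face contains a corner, and its corners are connected by uncrossed edges. Hence the regions cut out by any of these systems correspond to the components of $T$ minus the crossed edges.

In particular, $\Gamma_j$ divides $\Sigma$ into two connected subsurfaces. Comparing Euler characteristics gives $2-g\le2(2-|\Gamma_j|)$, so $|\Gamma_j|\le g+1$.

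Call the part of $\Sigma$ between $\Gamma_{j-1}$ and $\Gamma_j$ the $j$th *slab*. It contains $t_j$. Both sides of each system are connected, so every component of the slab has boundary in both $\Gamma_{j-1}$ and $\Gamma_j$. Its Euler characteristic is therefore at most 0, with equality only for an annulus. The two end pieces of $\Sigma$ have characteristic at most 1 each, so the slabs have total characteristic at least $-g$.

Thus all but at most $g$ slabs are unions of annuli, and some $(g+1)(2M+1)$ consecutive slabs are of this kind. Their annuli join up into at most $g+1$ tubes. One tube contains $2M+1$ terminals in distinct slabs. Call the vertex sets of its annuli *layers*. Each layer is connected, and edges between different layers join consecutive ones.

Let $t$ be the middle one of these terminals. By Menger's theorem there are $2p$ internally disjoint paths from $t$ to $t_0$. At least $p$ of them first leave the tube through the same end. Let $L_1,\dots,L_m$ be the layers, in order, that lie strictly on that side of the layer of $t$. At least $M$ of them contain a terminal, and $T[L_1\cup\dots\cup L_m]$ contains $p$ disjoint $L_1$–$L_m$ paths.

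**Step 3: almost monotone paths.** We use a minimal linkage argument, as in [6]. Choose such paths $P_1,\dots,P_p$, meeting $L_1\cup L_m$ only at their ends, with as few edges between layers as possible. We claim:

> $(**)$ If $y-x\ge p$, then no $P_i$ visits $L_y$ before $L_x$.

Suppose $P_i$ does. Let $e$ be an edge of $P_i$ between these visits that joins two layers. Let $K$ be the union of the paths and the graphs $T[L_j]$. By minimality and Menger's theorem, some set $S$ of at most $p-1$ vertices meets all $L_1$–$L_m$ paths of $K-e$.

The set $S$ meets each of the other $p-1$ paths, so it avoids $P_i$. It also avoids some layer $L_j$ with $x\le j\le y$. Both components of $P_i-e$ meet this connected layer. This gives an $L_1$–$L_m$ path in $K-e-S$, a contradiction.

**Step 4: the grid.** Let $\gamma_j$ be the curve between $L_j$ and $L_{j+1}$. The paths cut the annulus between $\gamma_1$ and $\gamma_{m-1}$ into $p$ discs. Number the paths cyclically.

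Let $1<j<m-1$. The curve $\gamma_j$ separates the ends of the annulus, so it contains an arc crossing the disc between $P_i$ and $P_{i+1}$. Take the ends in $L_j$ of the edges met by this arc. Consecutive ones are equal or adjacent. We obtain a *rung*: a $P_i$–$P_{i+1}$ path in $T[L_j]$ whose interior lies inside that disc.

Choose $pk^2$ layers $L_j$ that contain terminals, with indices at least $2p$ apart and $2p\le j\le m-2p$. In each, join the terminal to $P_1\cup\dots\cup P_p$ by a shortest path within the layer. At least $k^2$ of these paths end on the same $P_i$. Keep $k^2$ such layers, and for each kept $L_j$ take the $p$ rungs in $L_{j+p}$.

By $(**)$, each of $P_1,\dots,P_p$ splits into $k^2$ consecutive segments, one for each kept $j$, containing all its vertices in $L_j\cup L_{j+p}$. Contract these segments and the paths from the terminals. Delete the rungs in the disc opposite $P_i$. This gives a $(2k+1)\times k^2$ grid minor with a terminal in every branch set of the middle row.

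Number the middle row $1,\dots,k^2$. For $1\le u<k$ and $1\le x\le k$, join positions $uk+1-x$ and $uk+x$ by a path that moves $x$ steps away from the middle row, runs parallel to it, and returns. Use the upper half for odd $u$ and the lower half for even $u$. These paths are internally disjoint. Together with the middle row, they contain a subdivided $k\times k$ grid whose branch vertices are the $k^2$ positions. ∎

## 5. Instances with no red grid

**Proposition 6.** Fix $g,D,k$. There is a polynomial algorithm for $(g,D)$-instances that have no $k\times k$ grid minor rooted in the red vertices.

*Proof.* Take $a$ from Lemma 5, put $\ell=a^2$, and apply (F2) to $T$. For a bag $\beta$, let $T_\beta$ be obtained by contracting each component of $T-\beta$ to a vertex.

**Claim.** There are no $a$ red vertices whose images in $T_\beta$ have pairwise distance greater than $10\ell$.

Suppose $r_1,\dots,r_a$ are such vertices. A path of $T$ with $j$ vertices in $\beta$ projects to a walk of length at most $2j$. Hence:

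> $(\dagger)$ Every connected set containing two of the $r_i$ has more than $5\ell$ vertices in $\beta$.

Call a connected set $K$ a *pocket* if $|N(K)|\le a$ and $|K\cap\beta|\le\ell$. If $r_i$ lies in a pocket, choose a maximal such pocket $K_i$, and put $X_i=N[K_i]$ and $S_i=N(K_i)$. Otherwise put $X_i=S_i=\{r_i\}$.

Each $X_i$ is connected and has at most $2\ell$ vertices in $\beta$. By $(\dagger)$, the sets $X_i$ are at pairwise distance greater than $\ell\ge a$. Contract each $X_i$ to a vertex $t_i$. These vertices are at pairwise distance greater than $a$.

Suppose a set $\bar S$ of at most $a$ other vertices separates $t_i$ from $t_j$. Replace each $t_m\in\bar S$ by $S_m$, obtaining $S\subseteq V(T)$ with $|S|\le\ell$. A path can enter $X_m$ only through $S_m$. So $X_i$ and $X_j$ lie in different components of $T-S$. By (F2), one of these components, say $K\supseteq X_i$, has at most $\ell$ vertices in $\beta$.

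If $N(K)$ met some $X_m$ with $m\ne i$, then $K\cup X_m$ would violate $(\dagger)$. So $N(K)\subseteq\bar S$, and $K$ is a pocket containing $r_i$. Then $K_i$ exists and $K\supseteq N[K_i]\supsetneq K_i$, contradicting maximality.

Hence Lemma 5 applies to the vertices $t_i$. It yields a grid minor of $T$ rooted in the red vertices. This contradiction proves the claim.

**The algorithm.** For a node $x$ of the decomposition, let $V_x$ be the set of vertices that occur only in bags of the subtree at $x$. For each component $C$ of $T[V_x]$ we compute a table $\tau_C$. For each assignment to $N(C)$, it gives the minimum cost of the vertices in $C$ and the edges meeting $C$. We have $|N(C)|\le\ell$, and at the root $C=V(T)$. We work upwards from the leaves.

Let $\beta$ be the bag of $x$, and fix an assignment to $N(C)\subseteq\beta$. Set all costs not counted by $\tau_C$ to zero, and force this assignment by vertex costs.

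Every component $K$ of $T-\beta$ has $|N(K)|\le\ell$, and its table is known. Indeed, either $K$ is disjoint from $N[C]$ and its table is zero, or $K\subseteq C$ is a component of $T[V_{x'}]$ for a child $x'$.

Choose a maximal set of red vertices whose images in $T_\beta$ have pairwise distance greater than $10\ell$. Call these images centres. By the claim, there are fewer than $a$ centres.

In $T$, contract just those components $K$ of $T-\beta$ whose images in $T_\beta$ are within distance $10\ell$ of a centre. Make each new vertex red. Its values are the assignments to $N(K)$, and its cost is the table of $K$. Its incident edges forbid disagreement with its neighbours, and its loops cost zero.

Faces without red vertices are unchanged. So we obtain a $(g,D^\ell)$-instance with the same optimum. Every red vertex is within distance $10\ell$ of a centre, because the relevant shortest paths of $T_\beta$ are present in the new map. Proposition 4 computes the table entry.

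Each entry is computed starting from the original map $T$, so the domain sizes do not accumulate. ∎

## 6. From red grids to signed minors

The *stellation* of a cellularly embedded graph is obtained by placing a *face vertex* in each face and joining it to every corner of that face. If the graph has no loops, all faces of its stellation are triangles on three distinct vertices.

**Lemma 7.** For every planar signed graph $H$ and every $\alpha$ there is $k$ with the following property. Let $G^+$ be a 2-connected loopless signed multigraph, cellularly embedded with genus at most $\alpha$, and let $T$ be its stellation. Let $O\subseteq V(G^+)$ with $|O|\le\alpha$. Let $R$ consist of $N_{G^+}[O]$ and the face vertices of the faces with negative facial walk. If $T$ has a $k\times k$ grid minor rooted in $R$, then $H$ is a signed minor of $G^+-N_{G^+}[O]$.

*Proof.* Choose $m$ such that the underlying graph of $H$ is a minor of the $m\times m$ grid. Some signing of this grid has $H$ as a signed minor. So it suffices to find every signing of the grid. Let $\Lambda$ be the $(2m-1)\times(2m-1)$ grid.

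**Separated regions.** Take a wall in $T$ that follows the rooted grid minor. Each vertex $x$ of the underlying elementary wall has its own branch set. In that branch set, a shortest path from $R$ to the wall ends on a subdivided edge at $x$.

By (F3), there is a large flat subwall. Passing to one of $\alpha+1$ subwalls with disjoint discs, we may assume that its disc $\Delta$ avoids $O$.

Index the closed brick discs by pairs of integers in the usual way, and measure index distance in the maximum norm. Bricks that meet have index distance at most 1. Bricks whose indices differ by a unit vector meet. Away from the perimeter, the paths from $R$ show that every $3\times3$ block of bricks contains a vertex of $R$.

Assign to each vertex $(i,j)$ of $\Lambda$ the square of indices

$$[40i-10,40i+10]\times[40j-10,40j+10].$$

Assign to each edge of $\Lambda$ the straight segment of indices joining the midpoints of the facing sides of its two squares. For large $k$, all these indices are at distance more than 20 from the perimeter.

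For a vertex or edge $x$ of $\Lambda$, let $X_x$ be the set of vertices of $T$ in its closed bricks. These sets are connected, and $X_e$ meets $X_v$ when $v$ is an end of $e$. All other pairs have index distance at least 10. Every edge of $T$ in $\Delta$ lies in one closed brick, so those pairs are at distance at least 9 in $T$. For the same reason, all the sets are at distance at least 9 from $O$. In particular, each $X_v$ contains the face vertex of a negative face.

**Passing to $G^+$.** Let $G_x$ be the union of the boundaries of the faces of $G^+$ whose face vertices lie in $N_T[X_x]$. These faces lie inside $\Delta$.

Each such face is bounded by a cycle. Otherwise its facial walk repeats a vertex $v$. The two corresponding edges from the face vertex form a closed curve in $\Delta$ that meets $G^+$ only in $v$ and has vertices of $G^+$ on both sides. This contradicts 2-connectivity.

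Since $X_x$ is connected, these faces form a connected set in the dual. So $G_x$ is built by successively adding cycles that share an edge with earlier ones. It is therefore connected and has no cut vertex.

The graph $G_x$ lies within distance 2 of $X_x$. Hence the graphs $G_x$ avoid $N_{G^+}[O]$, and two of them meet exactly when they belong to an incident vertex and edge of $\Lambda$. For each edge $e=uv$ of $\Lambda$, choose a $G_u$–$G_v$ path in $G_e$. These connecting paths are pairwise disjoint.

Each $G_v$ contains a negative cycle. Any two distinct vertices of $G_v$ have disjoint paths to this cycle, so they are joined in $G_v$ by paths of both signs.

Now use spanning trees of the graphs $G_{(i,j)}$ with $i,j$ odd as the vertices of the $m\times m$ grid. Switch so that these trees are positive. Route each grid edge along two connecting paths and through the intermediate graph $G_v$. Inside $G_v$, choose a path that gives the route the required sign. ∎

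## 7. Proof of Theorem 1

### 7.1 Pieces with at most three attachments

**Lemma 8.** Let $Q$ be a simple 2-connected signed graph, and let $\Omega$ be a set of two or three of its vertices. There is a cycle $C$ with $|\Omega|$ disjoint $\Omega$–$C$ paths, possibly trivial. If $Q$ is unbalanced, $C$ can be chosen negative.

*Proof.* Call a cycle *good* if it is negative or $Q$ is balanced. If $|\Omega|=2$, any good cycle works by Menger's theorem.

Suppose $|\Omega|=3$ and the statement fails. Then every good cycle $C$ has a separation $(X,Y)$ of order at most 2 with $\Omega\subseteq X$ and $V(C)\subseteq Y$. Choose $C$ and $(X,Y)$ with $X$ minimal. By 2-connectivity, $X\cap Y=\{u,v\}$, and $Q[X]$ contains a $u$–$v$ path $P$ with an inner vertex.

The graph $Q[Y]$ has two disjoint paths from $\{u,v\}$ to $C$. So it has a $u$–$v$ path, and has one of each sign if $C$ is negative. Hence some good cycle $C'$ contains $P$. Let $(X',Y')$ be a separation for $C'$.

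Since $u,v\in Y'$, the separator of $(X\cap X',Y\cup Y')$ is contained in $X'\cap Y'$. Minimality now gives $X\subseteq X'$. But then $V(P)\subseteq X'\cap Y'$, although $P$ has at least three vertices. ∎

The next lemma is due to Billionnet and Minoux [2]. We include its short proof.

**Lemma 9.** Every submodular function of at most three $0/1$ variables is the minimum, over one extra variable $x_0$, of an affine function plus $\sum_{i<j}J_{ij}|x_i-x_j|$ with all $J_{ij}\ge0$.

*Proof.* Write the function as a multilinear polynomial with cubic coefficient $c$. Complementing all variables preserves submodularity and the required form, and negates $c$. So assume $c\le0$. Then

$$c\,x_1x_2x_3=\min_{x_0}\ c\,x_0(x_1+x_2+x_3-2).$$

The original quadratic coefficients are nonpositive by submodularity, and so are the new ones. Finally, $-2x_ix_j=|x_i-x_j|-x_i-x_j$. ∎

### 7.2 The recursion

Normalize $G$ and $H$ as in §2.1. Choose $p$ so that the all-negative $K_p$ has $H$ as a signed minor. This is possible because each edge of $H$ can be represented by a path of length 2 or 3.

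Take $t$ from (F5) and $\alpha$ from (F6). Put $c=\max(8p,3\alpha+3)$ and $r=c+1$. Take $h$ from (F6) and $\theta$ from (F4), and put $z=3(\theta+c)$.

We solve a more general problem: given $Z\subseteq V(G)$ with $|Z|\le z$, compute the minimum of $\Phi$ for every assignment to $Z$. If $|V(G)|\le z+1$, use brute force. Otherwise, first enlarge $Z$ to size $z+1$.

We will choose a set $X\subseteq V(G)$ such that, for every component $C$ of $G-X$, the set

$$Z_C=N(C)\cup(Z\cap C)$$

has size at most $z$. We recurse on $(G[N[C]],Z_C)$, keeping only the terms of $\Phi$ that involve $C$. This gives a table $\tau_C$.

The sets $N[C]\setminus Z_C=C\setminus Z$ are disjoint. Because $Z$ was enlarged, they are proper subsets of the original set $V(G)\setminus Z$. So the total number of calls is polynomial. It remains to choose $X$ and to combine the tables in polynomial time.

**Case 1: a balanced separator.** Suppose some $X$ with $|X|\le\theta$ leaves at most $2|Z|/3$ vertices of $Z$ in each component. Find it by exhaustive search. Then $|Z_C|\le\theta+2(z+1)/3\le z$. Combine the tables by trying all assignments to $X\cup Z$.

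If there is no such set, take the wall $W$ from (F4). Call a set $C$ *peripheral* if $|N(C)|\le c$ and some row of $W$ avoids $N[C]$. In that case, a column avoiding $N(C)$ meets this row, so it also avoids $N[C]$. Applying (F4) to the separation $(N[C],V(G)\setminus C)$ gives $|Z\cap C|<|Z|/3$. Hence $|Z_C|\le z$.

It therefore suffices to make all components of $G-X$ peripheral. Apply (F6) to $W$.

**Case 2: a clique minor.** The graph $G$ has no $K_p$ odd minor. Find by exhaustive search the set $A$ and the bipartite block $B$ given by (F5). Put $X=A\cup V(B)$.

Each component $C$ of $G-X$ has at most one neighbour in $B$, so $|A\cup N(C)|\le8p<t$. Some branch set avoids $A\cup N(C)$. It meets $B$, so it avoids $N[C]$. One of the $t$ rows that it meets avoids $N(C)$, and therefore avoids $N[C]$. So $C$ is peripheral.

Fix an assignment to $A\cup Z$. Each table now depends on at most one spin of $B$. What remains is a ground state problem on the balanced graph $B$. After switching, all its edges are positive, and it is a minimum cut problem.

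**Case 3: a near-embedding.** We reduce this case to Proposition 6 in the next two subsections.

### 7.3 Constructing the map

Let $B$ be the block of $G-A$ containing $W_0$. Call the vertices of $B\cap G_0$ *nodes*. There are at least $r\ge3$ nodes.

Intersect every vortex with $B$, and discard those left without edges. The *cells* are the edges of $G_0\cap B$ and the remaining small vortices, with isolated vertices removed. Give each edge cell a thin disc of its own.

Only nodes are shared between different cells or vortices. Since $B$ is 2-connected, every cell and every remaining large vortex contains at least two nodes.

**Splitting cells.** Suppose a cell is neither an edge nor 2-connected. Split it into two edge-disjoint subgraphs, each with an edge and without isolated vertices, that share at most one vertex. Make the shared vertex a node, if there is one.

Again each part has at least two nodes. So if a new node was created, each part contains an old node, and hence at most two old nodes. In all cases each part has at most three nodes, and the parts can be assigned subdiscs of the old disc.

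Repeat until every cell is an edge or is 2-connected. Write $\Omega(Q)$ for the set of nodes of a cell $Q$.

**The set $X$.** Let $S$ consist of the nodes and of the vertices of $B$ that lie in two consecutive bags of a large vortex. Put $X=A\cup S$. For a bag $X_j$ of a large vortex, let $Y_j=S\cap X_j$. Every vertex of $Y_j$ other than $w_j$ lies in a neighbouring bag, so $|Y_j|\le2\alpha+1$.

Let $C$ be a component of $G-X$. Each component of $G-A-V(B)$ has at most one neighbour in $B$. So one of the following holds:

1. $C$ avoids $B$ and has at most one neighbour in $S$.
2. $C\cap V(B)$ lies in one cell $Q$, and $N(C)\subseteq A\cup\Omega(Q)$.
3. $C\cap V(B)$ lies in one bag $X_j$, and $N(C)\subseteq A\cup Y_j$.

Thus $|N(C)|\le c$. There are $r>c$ rows of $W$ that contain a node. One of them avoids $N(C)$, and hence avoids $N[C]$. So $C$ is peripheral, and we obtain all the tables $\tau_C$ recursively.

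**The graph $G^+$.** Start with the nodes, and draw a gadget in each disc as follows.

- An edge cell is kept as it is.
- A 2-connected cell $Q$ is replaced by a digon or triangle on $\Omega(Q)$ that bounds a face. To define its signs, take the cycle and paths from Lemma 8. The paths divide the cycle into arcs, one for each new edge. The new edge gets the sign of the path formed by its arc and the two paths attached to that arc.
- A large vortex is replaced by a path $p_0p_1\dots p_m$ and a *hub* adjacent to all the $p_j$. Each $w_j\in V(B)$ is joined to $p_{j-1}$ and $p_j$. All these edges are positive.

Call the result $G^+$, and let $O$ be the set of hubs. The face of a 2-connected cell is negative exactly when the cell is unbalanced.

The graph $G^+-N[O]$ is a signed minor of $G$. The tree of a node is the union of its paths from Lemma 8, and the edges are represented by the arcs and the edge cells. So $G^+-N[O]$ has no $H$ signed minor.

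The graph $G^+$ is 2-connected. To see this, delete any vertex $v$. Every gadget remains connected and still contains a node. Any two remaining nodes are joined by a path in $B-v$. This path splits into segments between nodes, each within one cell or vortex. Each segment can be replaced by a path in the corresponding gadget that avoids $v$.

Make the embedding cellular by attaching a disc along each facial walk. This does not increase the genus. Let $T$ be the stellation. Colour red the hubs, the vertices $p_j$, and the face vertices of the negative faces. In each positive face, sign the new edges so that all its triangles are positive. Sign the other new edges arbitrarily.

By Lemma 7, $T$ has no $k\times k$ grid minor rooted in the red vertices, where $k$ depends only on $H$.

### 7.4 Assigning the costs

Fix an assignment to $A\cup Z$. We must minimize, over the spins of $S$, the sum of the tables $\tau_C$ and the terms of $\Phi$ within $X$. Force the values on $S\cap Z$ by vertex costs. Every nonconstant term now depends only on a single node, on a set $Y_j$, or on a set $\Omega(Q)$.

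We place these terms on $T$. Terms on single nodes and on edge cells stay where they are. All costs not specified below are zero, and red vertices with no specified domain have a single value.

**Large vortices.** For $j\ge1$, the values of $p_j$ are the assignments to $Y_j$. Each term belonging to the vortex becomes part of the cost of one suitable $p_j$. The edges $p_jp_{j+1}$ and $p_jw_j$ forbid disagreement. The sets $Y_j$ containing a given vertex are consecutive, so all copies of each spin agree.

**Unbalanced cells.** For a 2-connected cell $Q$, let $f_Q$ be the sum of the terms of its edges between nodes and the tables of the components that meet $Q$. This is a function of the spins of $\Omega(Q)$.

If $Q$ is unbalanced, its face vertex is red. Let the values of this vertex be the assignments to $\Omega(Q)$, and give it cost $f_Q$. Its edges forbid disagreement with the nodes.

**Balanced cells.** If $Q$ is 2-connected and balanced, choose $\pi:V(Q)\to\{\pm1\}$ with $\sigma_{uv}=\pi_u\pi_v$ on its edges. In the variables $x_v=(1+\pi_vs_v)/2$, each edge of $Q$ costs $J_{uv}|x_u-x_v|$, which is submodular.

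Edges to $A$, and components of $G-A-V(B)$ attached to $Q-\Omega(Q)$, contribute only functions of one variable. So $f_Q$ is obtained from a submodular function by fixing some variables and minimizing over others. Hence $f_Q$ is submodular in the variables $x_v$.

The gadget edges of $Q$ have signs $\pi_u\pi_v$. The triangles in its face are positive, so $\pi$ extends consistently to the face vertex. On all these edges, $|\delta_{uv}s|=|x_u-x_v|$. Apply Lemma 9 with the face vertex as the extra variable. This represents $f_Q$ by vertex costs and nonnegative coefficients $J_e$.

We have built an $(\alpha,D)$-instance with $D=2^{2\alpha+3}$. Up to a known constant, its optimum is the value we need. It has no $k\times k$ grid minor rooted in the red vertices, so Proposition 6 solves it in polynomial time.

Trying all assignments to $A\cup Z$ gives the table for $Z$. This completes Case 3 and the proof of Theorem 1. ∎
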